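\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\conv}{\mathrm{conv}\,}
\newcommand{\eps}{\varepsilon}

\title{Colorful Vector Balancing: Improved Constants and Partial Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V_1,\dots,V_n\subseteq B_\infty^d$ satisfy $0\in\sum_i\conv V_i$. We show that there are $v_i\in V_i$ with
\[
\|v_1+\dots+v_n\|_\infty\le(2.85+o(1))\sqrt d,
\]
and that they can be ordered so that every partial sum has norm $O(\sqrt d\ln d)$. The first estimate lowers the constant $22$ of Ambrus and Bozzai, and also the best known constant $2.9992$ in Spencer's theorem. The second determines the Steinitz constant of the maximum norm up to a logarithmic factor. We also find the optimal leading constant when there are few vectors, and the sharp bound in $\ell_p$ for $1\le p\le2$.
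\end{abstract}

\maketitle

\section{History and results}

In 1963, Dvoretzky \cite{D63} asked how short a signed sum of vectors from the unit ball $B_p^d$ of $\ell_p^d$ can always be made. B\'ar\'any and Grinberg \cite{BG81} replaced the pairs $\{\pm v_i\}$ by arbitrary families, which leads to the following problem.

\begin{question}[Colorful vector balancing]\label{q}
What is the least $C$ such that all families $V_1,\dots,V_n\subseteq B_p^d$ with
\begin{equation}\label{zero}
0\in\conv V_1+\dots+\conv V_n
\end{equation}
admit a selection $v_i\in V_i$ with $\|v_1+\dots+v_n\|_p\le C$?
\end{question}

They proved $C\le d$ for every norm, which is sharp for $p=1$. Our starting point is the following result.

\begin{theorem}[Ambrus, Bozzai \cite{AB24}]\label{AB}
In Question~\ref{q}, $C=\sqrt d$ for $p=2$, and $C\le22\sqrt d$ for $p=\infty$.
\end{theorem}

For $p=\infty$, the most studied special case is that of $d$ pairs $\{\pm v_i\}$. Here Spencer \cite{Sp85} obtained $5.32\sqrt d$, and Pesenti and Vladu \cite{PV} obtained $4.1\sqrt d+O(1)$. The strongest estimate we know of is recent.

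\begin{theorem}[Reis, Song \cite{RS26}]\label{RS}
Any $m$ vectors in $B_\infty^d$ have a signed sum of maximum norm at most $\sqrt{3m\operatorname{arsinh}(10d/m)}+4$. For $m=d$ this is less than $2.9992\sqrt d+4$.
\end{theorem}

The standard reductions lose a factor $2$ in passing to arbitrarily many pairs, and another factor $2$ in passing to general families \cite{AB24}. So Theorem~\ref{RS} gives about $12\sqrt d$ in Question~\ref{q}. The solution of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL26} gives $6\sqrt{2\pi d}$. Our first result avoids these losses and is new even for $d$ pairs.

\begin{theorem}[Colorful Balancing in Maximum Norm]\label{main}
Let $V_1,\dots,V_n\subseteq B_\infty^d$ satisfy \eqref{zero}. Then there are $v_i\in V_i$ with $\|\sum_iv_i\|_\infty\le C_d\sqrt d$, where $C_d\le4.75$ for every $d$, and
\[
\limsup_{d\to\infty}C_d\le2.85.
\]
\end{theorem}

When there are few vectors, we obtain the optimal leading constant. It is $\sqrt2$, where Theorem~\ref{RS} gives $\sqrt3$.

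\begin{theorem}[Few Vectors]\label{few}
In the setting of Theorem~\ref{main}, let $m=\sum_i(|V_i|-1)\ge1$ and suppose that $L=\ln(d/m)\ge2$. Then there are $v_i\in V_i$ with
\[
\Big\|\sum_iv_i\Big\|_\infty\le\Big(1+O\Big(\frac{\ln L}{L}\Big)\Big)\sqrt{2m\ln\frac dm}.
\]
If $L\to\infty$ and $L=o(m)$, this is sharp up to a factor $1+o(1)$, already for pairs $\{\pm v_i\}$.
\end{theorem}

The Euclidean half of Theorem~\ref{AB} is sharp, but it extends to the whole range between it and the theorem of B\'ar\'any and Grinberg.

\begin{theorem}[Colorful Balancing in $\ell_p$]\label{lp}
For $1\le p\le2$, the answer to Question~\ref{q} is $C=d^{1/p}$.
\end{theorem}

Finally, we control the partial sums as well. Grinberg and Sevast'yanov \cite{GS80} proved that in any $d$-dimensional normed space, vectors of norm at most $1$ with sum $0$ can be ordered so that all partial sums have norm at most $d$. The best such bound is the \emph{Steinitz constant} of the norm. It was conjectured to be $O(\sqrt d)$ for $p=2$ and $p=\infty$, and this order cannot be lowered; see \cite{Ba08}. The Euclidean case was recently settled in \cite{OA26}. By comparison of norms, that result gives $O(d^{1-1/p})$ for $p\ge2$. For $p=\infty$ we know of no earlier bound $o(d)$ that is independent of the number of vectors.

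\begin{theorem}[Partial Sums]\label{steinitz}
Let $d\ge2$ and $2\le p\le\infty$. Any $v_1,\dots,v_n\in B_p^d$ with sum $0$ can be ordered so that all partial sums have $\ell_p$-norm
\[
O\Big(\sqrt{\min(p,\ln d)\,d\ln d}\Big).
\]
In particular, the vectors selected in Theorem~\ref{main} can be ordered so that all partial sums have maximum norm $O(\sqrt d\ln d)$.
\end{theorem}

The second assertion follows from the first by subtracting the mean from each vector.

Two natural goals are not reached here. We do not determine the optimal constant in Theorem~\ref{main}. For $d$ pairs, Spielman conjectured that $2$ suffices, while $1$ does not suffice even asymptotically; see \cite{RS26}. Nor do we remove the logarithm from Theorem~\ref{steinitz}. We make no claims about running time.

\section{Reducing to a Low-Dimensional Face}

By Carath\'eodory's theorem, the families may be taken finite. As in \cite{AB24}, let $V=(V_1|\cdots|V_n)$ be the matrix whose columns are all the vectors, and let $V^j$ be its $j$th row. Let $\Delta_V$ be the product of the simplices of convex coefficients of the families. Its vertices correspond to selections.

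For $\lambda\in\Delta_V$, let $E(\lambda)$ be the linear space parallel to the smallest face containing $\lambda$, and put
\[
k(\lambda)=\dim E(\lambda),\qquad q(\lambda)=2\big(n-\|\lambda\|_2^2\big).
\]
If $\lambda$ has $m_i$ positive coordinates in the $i$th family, then $k(\lambda)=\sum_i(m_i-1)$. The first lemma is the Shapley--Folkman reduction used in \cite{BG81,AB24}.

\begin{lemma}\label{reduction}
If \eqref{zero} holds, then some $\lambda\in\Delta_V$ satisfies $V\lambda=0$ and $k(\lambda)\le d$.
\end{lemma}

\begin{proof}
If $\lambda$ is an extreme point of $\Delta_V\cap\ker V$, then $V$ is injective on $E(\lambda)$.
\end{proof}

The next lemma is the reason why general families will cost no more than pairs.

\begin{lemma}\label{trace}
We have $0\le q(\lambda)\le k(\lambda)$. If the families lie in $B_\infty^d$, then every orthonormal system $(u_l)$ in $E(\lambda)$ satisfies $\sum_l\langle V^j,u_l\rangle^2\le2k(\lambda)$ for each $j$.
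\end{lemma}

\begin{proof}
The $i$th family contributes between $0$ and $2(1-1/m_i)\le m_i-1$ to $q(\lambda)$. The space $E(\lambda)$ is supported on $\sum_{m_i\ge2}m_i\le2k(\lambda)$ coordinates, so Bessel's inequality gives the second claim.
\end{proof}

\section{The Case of the $\ell_p$-Norm, $1\le p\le2$}

The families $\{\pm e_i\}$, $i\le d$, show that $C\ge d^{1/p}$. As $p=1$ is covered by \cite{BG81}, Theorem~\ref{lp} follows from Lemma~\ref{reduction} and the next statement.

\begin{prop}[Vertex approximation in $\ell_p$]
Let $1<p\le2$ and $V_i\subseteq B_p^d$. For each $\lambda\in\Delta_V$ there is a vertex $\mu$ with $\|V\mu-V\lambda\|_p^p\le k(\lambda)$.
\end{prop}

\begin{proof}
Select independently from the families, with the probabilities given by $\lambda$. Adding one family at a time, it suffices to show that a random vector $X$ with $m\ge2$ possible values in $B_p^d$ satisfies
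\begin{equation}\label{step}
\EE\|y+X-\EE X\|_p^p\le\|y\|_p^p+m-1\qquad(y\in\R^d).
\end{equation}
We work in one coordinate at a time. The function $\phi(s)=|s|^p$ satisfies
\[
|\phi'(s)-\phi'(s')|\le p\,2^{2-p}|s-s'|^{p-1}.
\]
Put $w=y-\EE X$. Integrating this inequality and then using convexity gives an estimate of von Bahr--Esseen type:
\[
\EE\phi(w+X)\le\phi(w)+\phi'(w)\EE X+2^{2-p}\EE|X|^p\le\phi(y)+2\EE|X|^p.
\]
Summing over the coordinates proves \eqref{step} for $m\ge3$.

If $X$ takes the values $u,v$ with probabilities $\theta,1-\theta$, and $\ell=u-v$, then
\[
\EE\phi(y+X-\EE X)-\phi(y)=\theta(1-\theta)\ell\int_0^1\big[\phi'(y+s(1-\theta)\ell)-\phi'(y-s\theta\ell)\big]ds\le|\ell/2|^p.
\]
The sum over the coordinates is at most $\|(u-v)/2\|_p^p\le1$.
\end{proof}

\section{The Case of the Maximum Norm}

In this section and in Section~\ref{barrierproof}, the families lie in $B_\infty^d$. Like Reis and Song \cite{RS26}, we minimize a potential and take the trace of its Hessian on a subspace that keeps the dangerous rows fixed. Such subspaces also drive the walks in \cite{LM15,PV}. We begin with a sharper form of the skeleton approximation lemma of \cite{AB24}.

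\begin{lemma}[Skeleton Approximation]\label{skeleton}
Let $\alpha>1$ and $b,m>0$. If $q(\lambda)\le m$, there is $\mu\in\Delta_V$ with
\[
\|V\mu-V\lambda\|_\infty\le b\qquad\text{and}\qquad k(\mu)\le\frac{2\alpha}{\alpha-1}\,d\,e^{-b^2/(2\alpha m)}.
\]
\end{lemma}

\begin{proof}
Put $y=V(\mu-\lambda)$ and $\beta=b/(\alpha m)$. Let $\mu$ minimize
\[
P(\mu)=\ln\sum_j\cosh(\beta y_j)+\frac{\alpha\beta^2}2q(\mu)
\]
over the points of $\Delta_V$ with $\|y\|_\infty\le b$. Let $s$ be the number of rows with $|y_j|=b$. From $P(\mu)\le P(\lambda)$ we get
\[
s\le2de^{\alpha\beta^2m/2-\beta b}=2de^{-b^2/(2\alpha m)}.
\]
These rows vanish on a subspace of $E(\mu)$ of dimension $k'\ge k(\mu)-s$. For a unit vector $u$ in it, minimality gives
\[
0\le\partial_u^2P(\mu)\le\beta^2\,\frac{\sum_j\cosh(\beta y_j)\langle V^j,u\rangle^2}{\sum_j\cosh(\beta y_j)}-2\alpha\beta^2.
\]
Summing over an orthonormal basis and using Lemma~\ref{trace}, we find $\alpha k'\le k(\mu)$. Hence $k(\mu)\le\alpha s/(\alpha-1)$.
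\end{proof}

\begin{prop}[Vertex approximation in maximum norm]\label{vertex}
Let $0<m\le d$ and $q(\lambda)\le m$. There is a vertex $\mu$ with $\|V\mu-V\lambda\|_\infty\le4.75\sqrt d$. If $L=\ln(d/m)\ge2$, the bound can be replaced by $(1+O(\ln L/L))\sqrt{2mL}$.
\end{prop}

\begin{proof}
Fix $\alpha,R>1$ and apply Lemma~\ref{skeleton} repeatedly, choosing $b$ so that $q\le k\le mR^{-i}$ after $i$ steps. Eventually $k=0$, and the total error is at most
\[
\sqrt{2\alpha m}\sum_{i\ge0}R^{-i/2}\sqrt{\ln\Big(\frac{2\alpha}{\alpha-1}R^{i+1}\frac dm\Big)}.
\]
For the first claim take $m=d$, $\alpha=6/5$ and $R=100$. The series is then less than $3.06$, and $3.06\sqrt{2.4}<4.75$. For the second take $\alpha=1+1/L$ and $R=L^2$. The term $i=0$ contributes $(1+O(\ln L/L))\sqrt{2mL}$, and the others contribute $O(\sqrt{mL}/L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{few}]
For the upper bound, apply Proposition~\ref{vertex} to any $\lambda\in\Delta_V$ with $V\lambda=0$. For sharpness, fix $\eps\in(0,1)$ and take $v_1,\dots,v_m$ independent and uniform in $\{\pm1\}^d$. By the moderate deviation estimate for the binomial distribution, a coordinate of a given signed sum exceeds $(1-\eps)\sqrt{2mL}$ in absolute value with probability $\exp(-(1+o(1))(1-\eps)^2L)$. This is eventually at least $m/d$. So the expected number of signings with no such coordinate is at most $2^me^{-m}<1$.
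\end{proof}

To reach $2.85$ we control the whole distribution of the coordinates, rather than a single average. This is done in the following lemma, which is proved in Section~\ref{barrierproof}.

\begin{lemma}[Barrier Lemma]\label{barrier}
Let $\eps\in(0,1)$, let $d$ be sufficiently large in terms of $\eps$, and suppose that $\dim\Delta_V\le d$. For each $\lambda\in\Delta_V$ there is $\mu\in\Delta_V$ with $\|V\mu-V\lambda\|_\infty\le2.85\sqrt d$ and $q(\mu)\le\eps d$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\lambda$ from Lemma~\ref{reduction} and discard the vectors with coefficient $0$. Then $q(\lambda)\le\dim\Delta_V\le d$, so Proposition~\ref{vertex} gives $C_d\le4.75$. For small $\eps$ and large $d$, apply Lemma~\ref{barrier} and then Proposition~\ref{vertex} with $m=\eps d$. The total error is at most $(2.85+O(\sqrt{\eps\ln(1/\eps)}))\sqrt d$.
\end{proof}

\section{Useful Properties of Two Solutions of the Heat Equation}

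Fix $K=2.85$, $T=1.26$ and $z_0=0.7$. Let $G$ be a standard Gaussian variable, with density $\varphi$. For $0<\tau\le T$ put
\begin{align*}
H(z,\tau)&=2\EE(\sqrt\tau G-z)_+=2\sqrt\tau\,\varphi(z/\sqrt\tau)-2z\,\PP(G>z/\sqrt\tau),\\
g(z,\tau)&=e^{(\tau-T)/2}\sinh(K-z)-(K-z),
\end{align*}
and extend both to $\tau=0$ by continuity. For $\tau>0$ we have $H_\tau=\frac12H_{zz}>0$, and for $z<K$ we have $g_\tau=\frac12g_{zz}>0$.

\begin{lemma}\label{slope}
For $0\le\tau<T$, the function $g(\cdot,\tau)$ has a unique zero $b=b(\tau)$ in $(-\infty,K)$, and it is positive to the left of $b$. The zero is continuous in $\tau$ and satisfies $b>z_0$ and $|g_z(b,\tau)|\le T-\tau$.
\end{lemma}

\begin{proof}
The equation for $x=K-b$ is $\sinh(x)/x=e^{(T-\tau)/2}$, whose left side increases from $1$ to $\infty$. Also $g(z_0,\tau)\ge g(z_0,0)>0.1$. With $y_i=x^2/(\pi i)^2$, the product formula for $\sinh$ gives
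\[
|g_z(b,\tau)|=x\coth x-1=\sum_{i\ge1}\frac{2y_i}{1+y_i}\le2\sum_{i\ge1}\ln(1+y_i)=2\ln\frac{\sinh x}x=T-\tau.\qedhere
\]
\end{proof}

\begin{lemma}\label{kappa}
There is a smooth nondecreasing $\kappa:[0,T]\to[0.045,0.185]$ such that $\int_0^T\kappa<0.195$ and $\kappa(\tau)g(z_0,\tau)>H(z_0,\tau)$ on $[0,T]$.
\end{lemma}

\begin{proof}
All functions are evaluated at $z=z_0$. The ratio $H_\tau/g_\tau$ is proportional to $\tau^{-1/2}e^{-0.245/\tau-\tau/2}$, so it increases from $0$ and then decreases. Hence, for $c>0$, the function $cg-H$ starts positive and successively increases, decreases and increases, where the last two phases may be absent. Thus each set $\{H/g\ge c\}$ is an interval or empty. To four decimals:
\[
\begin{array}{c|ccccc}
\tau&0.16&0.25&0.36&0.49&0.87\\ \hline
H&0.0129&0.0367&0.0721&0.1166&0.2445\\
g&0.2929&0.4054&0.5498&0.7312&1.3340
\end{array}
\]
The five ratios $H/g$ are increasing. By the interval property, $H/g$ is therefore less than $0.045$, $0.091$, $0.132$, $0.160$ for $\tau$ up to $0.16$, $0.25$, $0.36$, $0.49$, respectively.

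On $[0.49,T]$ the function $H$ is concave in $\tau$, so $D=0.185g-H$ is convex. At $\tau=0.87$ we have $H_\tau=0.3227$ and $g_\tau=1.7420$ to four decimals, whence $D>0.002$ and $|D'|<0.001$ there. So $D>0$ on $[0.49,T]$.

The step function formed by these five upper bounds has integral $0.19316$. Take for $\kappa$ a sufficiently close smooth nondecreasing majorant with the same maximum.
\end{proof}

Put $W=\kappa g$. Wherever $W\ge0$ and $z\le K$, we have $W_\tau\ge\frac12W_{zz}\ge0$. We also need the change of time
\begin{equation}\label{time}
t=\int_\tau^T\Big(1-\frac43\kappa\Big),\qquad\sigma=-\frac{d\tau}{dt}=\Big(1-\frac43\kappa\Big)^{-1}.
\end{equation}
By Lemma~\ref{kappa}, $t>1$ at $\tau=0$. So $\tau$ is a smooth decreasing function of $t\in[0,1]$, and $\tau_0:=\tau(1)>0$. Since $\kappa\le0.185$, we have $T-\tau\le1.328\,t$.

\section{Proof of the Barrier Lemma}\label{barrierproof}

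We keep the integrated tail of the coordinates below both $H$ and $W_+$. The bound $W_+$ ensures that few rows reach $b(\tau)$, and these rows are held fixed. This speeds up the diffusion of the other rows, and \eqref{time} pays for the speed-up.

We choose small parameters $h\gg\delta\gg\eta>0$ in this order, depending only on $\eps$, and then take $d$ large.

\subsection*{The potential}
Let $\psi$ be a smooth convex function with $\psi(x)=x_+$ for $|x|\ge h$; in particular, $\psi(x)\ge x_+$ everywhere. For $\mu\in\Delta_V$ put
\[
y=\frac{V(\mu-\lambda)}{\sqrt d},\qquad t=\frac{q(\mu)}d\in[0,1],\qquad f(z)=\frac1d\sum_j\big(\psi(y_j-z)+\psi(-y_j-z)\big),
\]
and $\tau=\tau(t)$. Let $Z=(z_0+\delta\Z)\cap[-3,3]$. Let $\mu$ minimize
\[
P=t+\eta^{-3}\sum_{z\in Z}\big(f(z)-H(z,\tau)\big)_+^3+\eta^{-3}\sum_{z\in Z\cap[z_0,K]}\big(f(z)-W(z,\tau)_+\big)_+^3
\]
over the points of $\Delta_V$ with $\|y\|_\infty\le K$.

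At $\lambda$ both sums vanish. Indeed, there $f(z)=2(-z)_+\le H(z,\tau)$ for $|z|\ge h$, and $f(z)\le2h\le H(h,\tau_0)\le H(z,\tau)$ for $|z|<h$. Hence $P(\mu)\le1$, so at $\mu$
\begin{equation}\label{viol}
f\le H+\eta\ \text{ on }Z,\qquad f\le W_++\eta\ \text{ on }Z\cap[z_0,K].
\end{equation}
Suppose for contradiction that $t>\eps$ at $\mu$. Then $\tau$ lies in the compact interval $[\tau_0,\tau(\eps)]\subset(0,T)$. All estimates below are uniform on this interval.

\subsection*{Few rows are near the barrier}
Call row $j$ \emph{blocked} if $|y_j|\ge b-2h$, where $b=b(\tau)$, and let $s$ be the number of blocked rows. Take $z\in Z$ within $\delta$ of $b-\sqrt h$. By \eqref{viol} and Lemma~\ref{slope},
\[
\frac sd(b-2h-z)\le f(z)\le\kappa(T-\tau)(b-z)+O(h).
\]
Here and below, $\kappa$ stands for the number $\kappa(\tau)$. Thus $s/d\le1.328\,\kappa t+O(\sqrt h)\le1.33\,\kappa t$.

Let $E'\subseteq E(\mu)$ be the subspace orthogonal to the blocked rows and to the gradients in $\mu$ of $t$ and of all $f(z)$, $z\in Z$. Write $k=k(\mu)\ge td$ and $k'=\dim E'$. Since $\kappa\ge0.045$, for large $d$ we have
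\begin{equation}\label{dims}
\frac{k'}k\ge1-1.33\,\kappa-\frac{|Z|+1}{\eps d}\ge\frac{1.0001}\sigma.
\end{equation}
Rows with $|y_j|=K$ are blocked, so all small moves from $\mu$ in $E'$ are feasible.

\subsection*{The second-order condition}
In each term of $P$, replace $W_+$ by $W$ if $W\ge0$ at $\mu$, and by $0$ otherwise. The new potential $\widetilde P$ is $C^2$, is at least $P$, and equals $P$ at $\mu$. So $\mu$ also minimizes $\widetilde P$, and $\mathcal L\widetilde P\ge0$, where $\mathcal L$ is the Laplacian along $E'$ at $\mu$.

Consider a positive term of $\widetilde P$. It compares $f(z)$ with $\Gamma(z,\tau)$, where $\Gamma$ is $H$, $W$ or $0$. We claim that
\begin{equation}\label{claim}
\mathcal Lf(z)\le\mathcal L\Gamma(z,\tau).
\end{equation}
The gradient of $t$ vanishes on $E'$, and $\mathcal Lt=-4k'/d$. So \eqref{dims} and Lemma~\ref{trace} give
\[
\mathcal L\Gamma=\frac{4\sigma k'}d\Gamma_\tau\ge1.0001\,\frac{2k}d\Gamma_{zz}\ge0,\qquad\mathcal Lf(z)\le\frac{2k}df''(z).
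\]
If $|z|\ge b-h$, then $\psi''(\pm y_j-z)=0$ for every unblocked row. So $\mathcal Lf(z)=0$, and \eqref{claim} holds.

If $|z|<b-h$, then $\Gamma$ is $H$ or $W$. In the latter case $z\ne z_0$, because $f(z_0)\le H(z_0,\tau)+\eta<W(z_0,\tau)$. In both cases, therefore, \eqref{viol} gives $f\le\Gamma+\eta$ at $z\pm\delta$, while $f>\Gamma$ at $z$. As $|f'''|\le2\|\psi'''\|_\infty$, comparing second differences yields
\[
f''(z)\le\Gamma_{zz}+O_{\eps,h}(\delta)+2\eta/\delta^2\le1.0001\,\Gamma_{zz}.
\]
The last step uses that $\Gamma_{zz}$ is bounded below on $|z|\le b$ by a positive constant depending only on $\eps$. This proves \eqref{claim}.

The gradients of all the differences $f(z)-\Gamma$ vanish on $E'$. Hence the chain rule and \eqref{claim} give $\mathcal L\widetilde P\le\mathcal Lt=-4k'/d<0$. This contradiction shows that $t\le\eps$, and proves Lemma~\ref{barrier}.\qed

\section{Ordering the Selected Vectors}

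To prove Theorem~\ref{steinitz}, we group the vectors into $d^{O(d)}$ blocks with bounded sums, each of which essentially consists of copies of $d+1$ vectors. One lemma orders the blocks, and another orders the vectors inside a block.

By \cite{GS80} we may assume that $d$ is large. For $p\ge\ln d$, the $\ell_p$-norm is within a factor $e$ of the $\ell_{\ln d}$-norm, so we may also assume $2\le p\le\ln d$. Write $\|\cdot\|=\|\cdot\|_p$ and $\Phi(x)=\|x\|^2/(2p)$. The inequality $\|x+v\|^2+\|x-v\|^2\le2\|x\|^2+2(p-1)\|v\|^2$ from \cite{BCL94} gives
\begin{equation}\label{smooth}
\Phi(x+v)+\Phi(x-v)\le2\Phi(x)+\|v\|^2.
\end{equation}
All implied constants in this section are absolute.

\begin{lemma}[Short sequences]\label{short}
Any $n$ vectors in $B_p^d$ with sum $0$ can be ordered so that all partial sums have norm $O(\sqrt{p(d+\ln n)})$.
\end{lemma}

\begin{proof}
We first find signs, using a version for convex functions of Banaszczyk's transform and backward recursion \cite{Ba98,Ba12}. Let $\pi$ be the probability measure with density proportional to $e^{-\Phi/25}$, and let $B=e^{\Phi/50}$. By homogeneity, $\int B\,d\pi=2^{d/2}$. For $\|v\|\le1$ and an integrable convex function $f\ge B$, define
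\[
T_vf(x)=\min_{|s|\le2}\max_\pm f\big(x+(s\pm1)v\big).
\]
This function is convex. Since $[s-1,s+1]$ contains $1$ or $-1$, we have $\min_\pm f(x\pm v)\le T_vf(x)$.

We claim that $\int T_vf\,d\pi\le\int f\,d\pi$. Assume $v\ne0$ and restrict to a line parallel to $v$, parametrized in units of $v$. By \eqref{smooth}, the conditional density $\rho$ satisfies
\[
\tfrac12\big(\rho(x+s)+\rho(x-s)\big)\ge\rho(x)e^{-s^2/50}.
\]
Integrating over $s$ gives $\rho\le(50\pi)^{-1/2}<1/12$, with $\pi$ here the usual constant. Place the origin of the line so that $f(-1)=f(1)$, and let $D=f(1)-\min f$. On $[-2,2]$ we have $T_vf\le f(1)\le f+D$. For $x\ge2$ we have $T_vf(x)\le f(x-1)\le f(x)-D/2$, and symmetrically for $x\le-2$. As $[-2,2]$ has conditional measure at most $1/3$, the claim follows.

Given $v_1,\dots,v_n$ in any order, put $f_n=B$ and $f_{i-1}=T_{v_i}f_i+B$. By Jensen's inequality, $f_0(0)\le\int f_0\,d\pi\le(n+1)2^{d/2}$. Choose signs successively so that the signed partial sums $s_i$ satisfy $f_i(s_i)\le f_{i-1}(s_{i-1})$. Then $B(s_i)\le f_0(0)$, so $\|s_i\|\le S=O(\sqrt{p(d+\ln n)})$ for all $i$.

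We finish with Chobanyan's argument \cite{Ch94}. Take an order that minimizes the largest norm $\beta$ of a partial sum, and sign it as above. List the positive terms in order, followed by the negative terms in reverse order. As the total is $0$, each new partial sum is, up to sign, half the sum or difference of an old partial sum and a signed one. So $\beta\le(\beta+S)/2$, that is, $\beta\le S$.
\end{proof}

\begin{lemma}[Few distinct vectors]\label{types}
Let $U$ have columns $u_1,\dots,u_m\in B_p^d$, where $m\le d+1$, and let $\mathbf n=(n_1,\dots,n_m)$ be positive integers. There is a word with $n_a$ copies of each letter $a$ such that the vector $N$ of letter counts of any prefix satisfies $\|U(N-t\mathbf n)\|=O(\sqrt{pd\ln d})$ for some $t\in[0,1]$.
\end{lemma}

\begin{proof}
We construct step functions $N_a$ on $[0,1]$, rising from $0$ to $n_a$ by unit jumps, such that $x(t)=N(t)-t\mathbf n$ satisfies $\|Ux(t)\|=O(\sqrt{pd\ln d})$. Rare letters are scheduled first, and frequent letters compensate for their errors.

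Let $R=d^2$. Put $a$ in \emph{band} $j$ if $R^j\le n_a<R^{j+1}$. We treat the eight residues of $j$ modulo $8$ separately and add the errors. Within one residue class the jumps will occur at distinct times, so breaking ties costs $O(1)$. We may thus assume that the nonempty bands are $A_1,\dots,A_J$, with
\[
\nu_l\le n_a<R\nu_l\quad(a\in A_l),\qquad\nu_{l+1}\ge R^8\nu_l,
\]
where each $\nu_l$ is a power of $R$. Put $\delta_l=\min(1,R/\nu_l)$, so that $\delta_{l+1}\le R^{-7}\delta_l$.

\emph{The excess of a band.} On $\R^m$, let $F(x)=\Phi(Ux)+\frac12\|x\|_2^2$ and $|x|^2=\|Ux\|^2+\|x\|_2^2$. Let $F_l$ be the function of the first $l$ bands obtained by minimizing $F$ over the other coordinates. Thus $F_0=0$ and $F_J=F$. Each $F_l$ is convex and inherits from \eqref{smooth} the inequality
\[
F_l(w+v)+F_l(w-v)\le2F_l(w)+|v|^2.
\]
Since $F_{l-1}$ is convex, the \emph{excess} $X_l=F_l-F_{l-1}$ satisfies the same inequality. It is nonnegative, so
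\begin{equation}\label{excess}
X_l(w+v)\le2X_l(w)+|v|^2.
\end{equation}
It is also convex in the coordinates of $A_l$.

We schedule the bands in turn, so that for each $l$:
\begin{itemize}
\item[(i)] $X_l(x(t))=O(|A_l|\ln d)$ for all $t$;
\item[(ii)] any two jumps in the first $l$ bands are more than $R^{-7}\delta_l$ apart.
\end{itemize}
Summing (i) gives $F(x(t))=O(d\ln d)$, which proves the lemma.

Suppose the earlier bands are scheduled, and let $z(t)$ be their part of $x(t)$. In what follows, $N$ and $\mathbf n$ are restricted to $A_l$, and $r=|A_l|$. If $\zeta\in[-1,1]^{A_l}$ has independent mean-zero coordinates, then $\EE\|U\zeta\|=O(\sqrt{pr})$ by Khintchine's inequality. Since $p\le\ln d$, the bounded differences inequality gives
\begin{equation}\label{conc}
|\zeta|^2=O(r\ln d)\quad\text{with probability at least }1-d^{-20}.
\end{equation}

\emph{Endpoints of cells.} Let $c(t)$ minimize $F_l(z(t),\cdot)$, so that $X_l(z(t),c(t))=0$. Then $c(0)=c(1)=0$. Also $\|c(t)\|_2^2\le2F_{l-1}(z(t))=O(d\ln d)$, so $\|c(t)\|_2\le d$. Divide $[0,1]$ into cells of length $\delta_l$. At each endpoint $t$, round $t\mathbf n+c(t)$ at random to an integer vector $N(t)$. By \eqref{conc}, we can make the error $\xi$ satisfy $|\xi|^2=O(r\ln d)$. This gives $N(0)=0$ and $N(1)=\mathbf n$.

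The increments $h_a$ of $N_a$ over a cell lie in $[1,2R^2]$. Indeed, if there is only one cell then $h_a=n_a$. Otherwise $h_a$ is within $2d+2$ of $n_a\delta_l\in[R,R^2]$.

\emph{Inside a cell.} For a cell $[t_0,t_1]$ and $t=t_0+s\delta_l$, set
\[
N_a(t)=N_a(t_0)+\lfloor sh_a+\theta_a\rfloor,\qquad\zeta_a(s)=\lfloor sh_a+\theta_a\rfloor-sh_a,
\]
with $\theta_a$ independent and uniform in $(0,1)$. The probability that letter $a$ jumps within $R^{-7}$ of a given value of $s$ is at most $4R^{-5}$. The cell has two endpoints, at most one earlier jump by (ii), and at most $2mR^2$ jumps of other letters in $A_l$. So with probability $1-O(d^{-4})$, each new jump is more than $R^{-7}$ away in $s$ from all of these. Jumps of a single letter are at least $1/(2R^2)$ apart in $s$. With probability $1-O(d^{-6})$, the bound \eqref{conc} holds for $\zeta(s)$ at all $s\in R^{-7}\Z\cap[0,1]$.

In every cell, fix $\theta$ with both properties. Then (ii) holds. Between consecutive grid values of $s$ there is at most one jump, so $|\zeta(s)|^2=O(r\ln d)$ for all $s$.

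It remains to check (i). Within the cell, $z$ has at most one jump, and each of its coordinates drifts by at most $R^{-6}$. So $|z(t)-z(t_i)|=O(1)$, and \eqref{excess} gives $X_l(z(t),c(t_i))=O(1)$ for $i=0,1$. By convexity, the same bound holds at $\bar c=(1-s)c(t_0)+sc(t_1)$. Finally, $N(t)-t\mathbf n-\bar c$ is $\zeta(s)$ plus a convex combination of two endpoint errors. A second application of \eqref{excess} gives (i), with a constant independent of $l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{steinitz}]
\emph{Types.} Partition $B_p^d$ into $d^{O(d)}$ sets of diameter at most $d^{-3}$. Vectors in the same set have the same \emph{type}. Let type $a$ have $n_a\ge1$ vectors, with mean $u_a$, and let $U$ have columns $u_a$. Then $U\mathbf n=0$. Apply \cite{GS80} to the differences $v-u_a$ to list the vectors of each type. Any $j$ consecutive vectors in the list for $a$ then have sum within $2d^{-2}$ of $ju_a$.

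\emph{Portions with few types.} By Carath\'eodory's theorem, $\ker U$ contains a nonzero nonnegative vector supported on at most $d+1$ elements of the support of $\mathbf n$. Subtract its largest possible multiple from $\mathbf n$, and repeat. The support shrinks each time. We obtain a monotone polygonal path $\gamma$ in $\ker U$ from $0$ to $\mathbf n$, with $d^{O(d)}$ edges, each of which changes at most $d+1$ coordinates.

Traverse $\gamma$. Whenever $\lfloor\gamma_a\rfloor$ increases, write down the next vector of type $a$, breaking ties arbitrarily. Call the vectors written along one edge a \emph{portion}. In a prefix of a portion, the count of each type differs by at most $1$ from the corresponding increment of $\gamma$. Hence the partial sums of a portion have norm at most $d+2$.

\emph{Blocks.} Partition the ball of radius $d+2$ into $d^{O(d)}$ sets of diameter at most $1$. Starting from the empty sum of a portion, skip to the last partial sum in the same set, take one further step if there is one, and repeat. No set is used twice. This cuts the portion into $d^{O(d)}$ consecutive blocks, each with sum of norm at most $1$.

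In total there are $d^{O(d)}$ blocks, and their sums add up to $0$. By Lemma~\ref{short}, they can be ordered so that the partial sums at the ends of blocks have norm $O(\sqrt{pd\ln d})$.

A block has at most $d+1$ types, and it contains consecutive vectors from the list of each. Reorder it by Lemma~\ref{types}, keeping the order within each type. Replacing the vectors by their means changes each partial sum of the block by at most $2(d+1)d^{-2}\le1$. In particular, the means in the block have a sum of norm at most $2$. So the partial sums inside a block also have norm $O(\sqrt{pd\ln d})$. Adding the two estimates completes the proof.
\end{proof}

\end{document}
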